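\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\FS}{\operatorname{FS}}
\newcommand{\FSop}{\operatorname{FS^{op}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\gr}{\operatorname{gr}}

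\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\Large\bf Moduli of stable curves, {\boldmath$\FSop$}-modules, and the growth of Betti numbers}\\

{\small
\begin{quote}
\noindent{\em Abstract.}
We determine how the homology of the moduli stack $\Mb_{g,n}$ grows with $n$ when the genus $g$ and the degree $i$ are fixed. We show that the integral homology groups form a finitely generated $\FSop$-module of exponential growth rate at most $\lfloor i/2\rfloor+1$, and we find the leading term of the Betti numbers for every $g$ and $i$. Rationally, for $i>0$, this module is generated in degrees at most $3i/2+1$ and related in degrees at most $3i/2+2$. None of these bounds involves the genus, and those on growth and generation are optimal for every even $i$. The results on integral finite generation and growth rate extend to stable maps with arbitrary projective target.
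\end{quote}}

\section{Introduction}
Let $\Mb_{g,n}$ be the moduli stack of stable complex curves of genus $g$ with $n$ marked points, and let $b_i(\Mb_{g,n})$ be its $i^\text{th}$ Betti number. For fixed $g$ and $i$, these numbers typically grow exponentially with $n$. Tosteson \cite{To1} showed that the groups $H_i(\Mb_{g,n};\Q)$ form a finitely generated module over $\FSop$, the opposite of the category of finite sets and surjections. He deduced that $\sum_n b_i(\Mb_{g,n})u^n$ is rational, with poles among $1,1/2,\ldots,1/c$ for a constant $c$ of order $g^2i^2$. He later treated stable maps \cite{To2}, and Chang-Lee, Kannan, and Tosteson \cite{CKT} proved that $H_i(\Mb_{g,\bullet};\Q)$ is generated in degrees at most $g+5i$. Finiteness theorems in which the genus also varies appear in \cite{CLP2,Chen}.

This work leaves three questions open. What is the true growth of the Betti numbers? What is the best bound on the degree of generation, and must it depend on the genus? Does finite generation hold over the integers? The first question was answered in genus zero by Aluffi, Chen, and Marcolli \cite{ACM}. See also \cite{Kiem} for formulas in genus one, and \cite{CK} for the complementary regime of degrees near the middle dimension. Here we answer all three questions.
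\begin{itemize}
\item The $\FSop$-module $H_i(\Mb_{g,\bullet};\Z)$ is finitely generated, so its torsion is killed by an integer independent of $n$. Over any field, the generating function of the Betti numbers is rational, with poles in $\{1/j\mid 1\leq j\leq\lfloor i/2\rfloor+1\}$. Every Specht module in $H_i(\Mb_{g,n};\Q)$ has at most $i+1$ rows (Theorem \ref{main} and Corollary \ref{cor}).
\item For $k\geq1$ and $n\to\infty$, we have (Theorem \ref{asymp})
\begin{align*}
b_{2k}(\Mb_{g,n})&\sim\binom{g+k}{k}\frac{(k+1)^{n+k-1}}{(k+1)!}&&(g\geq0),\\
b_{2k+11}(\Mb_{g,n})&\sim2\binom{g+k-2}{k-1}\frac{n^{10}\,(k+1)^{n+k-11}}{10!\;k!}&&(g\geq1).
\end{align*}
The Betti numbers not covered by these formulas are already known exactly \cite{Keel,BFP,CLP1}.
\item For $i>0$, the module $H_i(\Mb_{g,\bullet};\Q)$ is generated in degrees $\leq3i/2+1$ and related in degrees $\leq3i/2+2$. The first bound is attained in genus zero for every even $i$ (Theorem \ref{pres} and Proposition \ref{sharp}).
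\end{itemize}
The statements in the first item have a relative version for any family of nodal curves. In particular, they hold for the spaces $\Mb_{g,n}(X,\beta)$ of stable maps, with the same bounds on poles and rows for every target and curve class (Theorem \ref{rel}).

Our method is the one that Proudfoot and Young \cite{PY} introduced for Kazhdan-Lusztig coefficients of braid matroids. One makes $\FSop$ act on the spectral sequence of a stratification, writes the first page as a sum over ways of distributing points among boundedly many pieces, and applies the Noetherian theorem of Sam and Snowden \cite{SS}. As Tosteson observed, $\FSop$ does not act on the spectral sequence of the usual stratification of $\Mb_{g,n}$. We therefore run the argument on a Hassett space in which marked points may collide, where it does act, and restore the rational tails afterward.

\section{Stable curves and light points}\label{sec:curves}
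Homology has integer coefficients unless otherwise indicated. The homology of a Deligne-Mumford stack means that of the geometric realization of the nerve of an \'etale atlas. Let $\FS$ be the category of finite sets and surjections, in which we allow the empty set as an isolated object. An {\bf $\FSop$-module} is a contravariant functor from $\FS$ to abelian groups.

Let $C\to B$ be a family of prestable curves with $r\geq0$ markings. For a finite set $E$, let $\pi:C[E]\to B$ be the space of {\bf stable configurations} on the fibers. A point over $b$ is a prestable curve $C'$ of the same genus as $C_b$, marked by $[r]\sqcup E$, together with a map $C'\to C_b$ that contracts trees of rational curves and respects the first $r$ markings. Each contracted component must have at least three special points. The map $\pi$ is proper and representable, and its formation commutes with base change. If $C$ is the universal curve over $\Mb_{g,r}$ or $\Mb_{g,r}(X,\beta)$, then $C[E]$ is $\Mb_{g,[r]\sqcup E}$ or $\Mb_{g,[r]\sqcup E}(X,\beta)$, respectively \cite{Kn,BM}.

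Given a surjection $f:E\to F$, we obtain a map $\gamma_f:C[F]\to C[E]$ by attaching, at each marking $c$ with $|f^{-1}(c)|\geq2$, a fixed stable rational curve that carries the markings $f^{-1}(c)$. The spaces $\Mb_{0,m}$ are connected, so $\gamma_f$ is well defined and functorial up to homotopy over $B$. Thus $H_i(C[\bullet])$ is an $\FSop$-module. The same construction applies to $H_i(\Mb_{g,\bullet})$, which we set equal to zero in the unstable range. This is the module structure of \cite{To1}.

Fix a stable curve of genus $g$ with $s\geq1$ markings, and let $W$ be a polydisc carrying its Kuranishi family. We choose coordinates so that each node persists exactly along a coordinate hyperplane. For a set $I$ of nodes, let $W_I\subset W$ be the stratum where exactly these nodes persist. It is a product of discs and punctured discs.

\begin{lemma}\label{constr}
Let $E$ be a finite set.
\begin{enumerate}
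\item Let $C\to W$ be the Kuranishi family, with any subset of its markings forgotten and no components contracted. The inclusion of the central fiber into $C[E]$ is an isomorphism on homology.
\item For any family $C$ over a variety $B$, the sheaves $R^q\pi_*(\Q/\Z)$ are locally constant on each locus where the number of nodes is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Deforming a point $C'\to C_b$ of the universal configuration space is equivalent to deforming the marked curve $C'$ \cite[Section 2]{Co}. In part 1 the family $C$ is versal, so $C[E]$ is a manifold on which the singular curves form a normal crossing divisor. Each stratum maps submersively to some $W_I$, since equisingular deformations of $C_b$ lift to $C'$. By Thom's isotopy lemma and proper base change, $R\pi_*(\Q/\Z)$ has locally constant cohomology on each $W_I$. The hypercohomology of such a complex on a polydisc is its stalk at the origin. Since cohomology with coefficients in $\Q/\Z$ is the character group of homology, part 1 follows.

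Any family is locally pulled back from one as in part 1: add local sections to make it stable. This gives part 2.
\end{proof}

Let $Y_E:=W\times_{\Mb_{g,s}}\Mb_{g,[s]\sqcup E}$. Define $L_E$ in the same way, using instead Hassett's space \cite{Has} with weight $1$ on $[s]$ and a sufficiently small weight on $E$. A point of $L_E$ over $w\in W$ is obtained from the curve $C_w$ by inserting chains of rational curves at some nodes and markings, and then choosing {\bf light points} $x_e$ for $e\in E$. The light points must avoid the nodes and the $s$ markings, and every inserted component must contain at least one of them, but they may coincide with each other.

The space $L_E$ is a complex manifold on which the singular curves form a normal crossing divisor. Contracting the rational tails marked only by elements of $E$ gives a proper map $\rho:Y_E\to L_E$. A surjection $f:E\to F$ gives a closed embedding
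$$\Delta_f:L_F\to L_E,\qquad x_e:=x_{f(e)},$$
which is strictly functorial and satisfies $\rho\circ\gamma_f=\Delta_f\circ\rho$. Forgetting all but one light point from each fiber of $f$ defines a left inverse to $\Delta_f$.

\section{{\boldmath$\FSop$}-modules}\label{sec:fs}
Let $P_d(E)$ and $Q_d(E)$ be the free abelian groups on the surjections and on all maps from $E$ to $[d]$, respectively. A module is {\bf finitely generated} if it is a quotient of a finite sum of the projective modules $P_d$. Sorting maps by their images shows that $Q_d$ is such a sum. We use two theorems of Sam and Snowden \cite[Corollaries 8.1.3 and 8.1.4]{SS}. Over a Noetherian ring, submodules of finitely generated $\FSop$-modules are finitely generated. Over a field, the series $\sum_n\dim N(n)u^n$ of a finitely generated module $N$ is rational, and its poles are reciprocals of positive integers.

Let $V(E):=\Z^E$, with maps given by pullback of functions. We say that a module has {\bf level {\boldmath$\leq w$}} if it admits a finite filtration in which each quotient is a subquotient of some
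$$Q_d\otimes V^{\otimes q}\qquad\text{with $d\geq1$, $q\geq0$, and $2(d-1)+q\leq w$.}$$
This property passes to subquotients and extensions. It plays the role of smallness in \cite{PY}, but it records exponential and polynomial growth separately.

\begin{theorem}\label{level}
Suppose that $N$ has level $\leq w$.
\begin{enumerate}
\item The module $N$ is finitely generated, and a single positive integer kills the torsion of every $N(n)$.
\item For any field $\F$, the dimensions of $N(n)\otimes\F$ and of $\Tor_1^\Z(N(n),\F)$ have rational generating functions with poles in $\{1/j\mid1\leq j\leq\lfloor w/2\rfloor+1\}$. If $w=2k$, the pole at $1/(k+1)$ is at worst simple.
\item Every Specht module in $N(n)\otimes\Q$ has at most $w+1$ rows.
\end{enumerate}
\end{theorem}

\begin{proof}
Taking indicator functions gives a surjection $Q_2\to V$, so $Q_d\otimes V^{\otimes q}$ is a quotient of $Q_{2^qd}$. Hence $N$ and all of its submodules are finitely generated. Applying this to the torsion submodule proves statement 1.

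It also follows that the two modules in statement 2 are finitely generated over $\F$. A subquotient of $(Q_d\otimes V^{\otimes q})(n)$ is generated as a group by $d^nn^q$ elements. The dimensions in question are therefore $O\big(n^w(\lfloor w/2\rfloor+1)^n\big)$, and $O((k+1)^n)$ if $w=2k$. This gives the restrictions on poles.

By Schur-Weyl duality, the constituents of $(\Q^d)^{\otimes n}$ have at most $d$ rows. Tensoring with $\Q^n$ amounts to restricting to $S_{n-1}$ and inducing back, which adds at most one row. Statement 3 follows because $d+q\leq w+1$.
\end{proof}

The {\bf convolution} of two modules, and the {\bf shift} of a module by a finite set $T$, are given by
$$(N*N')(E):=\bigoplus_{E=A\sqcup A'}N(A)\otimes N'(A')\qquad\text{and}\qquad N_T(E):=N(T\sqcup E).$$
The next lemma is the analogue for level of the two closure lemmas in \cite[Section 4]{PY}.

\begin{lemma}\label{conv}
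If $N$ has level $\leq w$ and $N'$ has level $\leq w'$, then $N*N'$ has level $\leq w+w'+2$, and $N_T$ has level $\leq w$.
\end{lemma}

\begin{proof}
Filtrations of $N$ and $N'$ induce a filtration of $N*N'$ whose pieces are quotients of convolutions of pieces. We may therefore assume that $N$ and $N'$ are submodules of $Q_d\otimes V^{\otimes q}$ and $Q_{d'}\otimes V^{\otimes q'}$. Their values are then free abelian groups, and extending functions by zero embeds $N*N'$ into $Q_{d+d'}\otimes V^{\otimes(q+q')}$. This proves the first claim. Shifting is exact and commutes with tensor products. It takes $Q_d$ to a sum of copies of $Q_d$, and $V$ to $V\oplus Q_1^{\oplus|T|}$, which proves the second.
\end{proof}

\begin{lemma}\label{cover}
Let $Z_E$ be spaces over a base $B$, contravariant in $E\in\FS$ up to homotopy over $B$. Suppose that $B$ has a finite open cover in which each nonempty intersection $U$ contains a point $b$ such that $H_*(Z_E|_b)\to H_*(Z_E|_U)$ is an isomorphism for all $E$. If $H_q(Z_\bullet|_b)$ has level $\leq q+c$ for all $q$ and $b$, then $H_i(Z_\bullet)$ has level $\leq i+c$ for all $i$.
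\end{lemma}

\begin{proof}
The Mayer-Vietoris spectral sequence of the cover is a spectral sequence of $\FSop$-modules. Its term $E^1_{p,q}$ is a finite sum of modules $H_q(Z_\bullet|_b)$, and only terms with $q\leq i$ contribute to $H_i$.
\end{proof}

\section{The spectral sequence}\label{sec:ss}
Let $L_E^p\subset L_E$ be the locus of curves with exactly $p$ nodes, a submanifold of codimension $p$. Filter $L_E$ by the open sets $U_p$ of curves with at most $p$ nodes. The Thom isomorphism $H_i(U_p,U_{p-1})\cong H_{i-2p}(L_E^p)$ yields a spectral sequence
\begin{equation}\label{gysin}
E^1_{p,q}=H_{q-p}(L_E^p)\;\Longrightarrow\;H_{p+q}(L_E).
\end{equation}
The maps $\Delta_f$ do not change the underlying curve. They therefore preserve the filtration and identify the normal bundles of the strata, so \eqref{gysin} is a spectral sequence of $\FSop$-modules.

\begin{proposition}\label{light}
The module $H_i(L_\bullet)$ has level $\leq i$.
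\end{proposition}

\begin{proof}
By \eqref{gysin}, it is enough to show that $H_j(L^p_\bullet)$ has level $\leq j+2p$. We split $L^p_E$ according to the set $I$ of nodes of $C_w$ and the lengths of the inserted chains. There are finitely many possibilities, they do not depend on $E$, and each is preserved by the maps $\Delta_f$.

Fix one of them, and let $a$ be the number of inserted components. For $w\in W_I$, let $\Sigma_1,\ldots,\Sigma_c$ be the connected components of the complement of the nodes and markings in $C_w$. The corresponding part of $L_E^p$ is a fiber bundle over $W_I$, with fiber
\begin{equation}\label{fiber}
\bigsqcup_{E=E_1\sqcup\cdots\sqcup E_{c+a}}\;\;\prod_{v=1}^c\Sigma_v^{E_v}\;\times\prod_{v=c+1}^{c+a}(\C^\times)^{E_v}/\C^\times,
\end{equation}
where $E_v$ is required to be nonempty for $v>c$. The dual graph is connected and has $p$ edges, so $c+a\leq p+1$.

Since $s\geq1$, each $\Sigma_v$ is noncompact, hence homotopy equivalent to a wedge of $m$ circles for some $m$. Including the wedge into the $m$-torus and applying the K\"unneth formula, we obtain embeddings of $\FSop$-modules
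$$H_q(\Sigma_v^\bullet)\subset\textstyle\bigwedge^q(V^{\oplus m})\subset(V^{\oplus m})^{\otimes q}.$$
Likewise, $H_q\big((\C^\times)^\bullet/\C^\times\big)$, taken to be zero on the empty set, is a quotient of $V^{\otimes q}$. Both modules have level $\leq q$, and both take values in free abelian groups.

The degree $q$ homology of \eqref{fiber} is thus a finite sum of convolutions of at most $p+1$ modules whose levels add up to at most $q$. It has level $\leq q+2p$ by Lemma \ref{conv}. Applying Lemma \ref{cover} to a finite good cover of $W_I$ completes the proof.
\end{proof}

\section{Rational tails}\label{sec:tails}
We now pass from $L_E$ to $Y_E$. For $S\subset E$ with $|S|\geq2$, let $D_S\subset Y_E$ be the smooth divisor of curves with a rational tail marked exactly by $S$, and let $\delta_S\in H^2(Y_E)$ be its class. For a singleton, put $\delta_{\{e\}}:=-\psi_e$. With this convention, for any surjection $f:E\to F$ and any nonempty $S\subset E$, we have
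\begin{equation}\label{pull}
\gamma_f^*\delta_S=\begin{cases}\delta_{f(S)}&\text{if $S$ is a union of fibers of $f$,}\\0&\text{otherwise.}\end{cases}
\end{equation}
It suffices to check this when $f$ identifies two elements $a$ and $b$, so that $\gamma_f$ is the inclusion of $D_{\{a,b\}}$. The case $S=\{a,b\}$ is the formula for the normal bundle. The classes $\psi_a$ and $\psi_b$ restrict to zero, and the other cotangent classes restrict to themselves. Every other divisor $D_S$ is disjoint from $D_{\{a,b\}}$ if $S$ separates $a$ from $b$, and meets it transversally in $D_{f(S)}$ if it does not.

For a tuple $S_\bullet=(S_1,\ldots,S_k)$ of nonempty subsets of $E$, where $k\geq0$, define
$$\Phi_{S_\bullet}:H_i(Y_E)\to H_{i-2k}(L_E),\qquad\alpha\mapsto\rho_*\big(\delta_{S_1}\cdots\delta_{S_k}\cap\alpha\big).$$
A collection $\cS$ of subsets is {\bf nested} if any two members are comparable or disjoint. In that case, let $\Delta_\cS\subset L_E$ be the locus where $x_a=x_b$ whenever $a$ and $b$ lie in a common member of $\cS$. This is the image of some $\Delta_f$, hence a retract of $L_E$. The divisors $D_S$ for $S\in\cS$ with $|S|\geq2$ meet transversally in a submanifold $D_\cS$, and $\rho(D_\cS)\subset\Delta_\cS$.

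The following lemma is a form of the blow-up decomposition of Fulton and MacPherson \cite{FM} and Li \cite{Li}.

\begin{lemma}\label{inj}
If $\Phi_{S_\bullet}(\alpha)=0$ for every tuple $S_\bullet$, then $\alpha=0$.
\end{lemma}

\begin{proof}
Let $\cS$ be a nested collection of subsets of size at least 2. For $S\in\cS$, let $c_S$ be the number of blocks in the partition of $S$ into singletons and maximal members of $\cS$ properly contained in $S$. Call a monomial $\mu=\prod_{S\in\cS}\delta_S^{m_S}$ {\bf admissible} if $0<m_S<c_S-1$ for all $S\in\cS$, and put $|\mu|:=\sum m_S$. Pulling back to $D_\cS$, multiplying by $\prod\delta_S^{m_S-1}$, and applying the Gysin map defines a morphism $\Z_{\Delta_\cS}[-2|\mu|]\to R\rho_*\Z$. Its composition with the restriction from $\Z_{L_E}[-2|\mu|]$ is the class $\mu$. We claim that
\begin{equation}\label{decomp}
\bigoplus_{\mu\text{ admissible}}\Z_{\Delta_\cS}[-2|\mu|]\longrightarrow R\rho_*\Z
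\end{equation}
is an isomorphism.

Let $x\in L_E$, and partition $E$ according to which light points coincide. Then $\rho^{-1}(x)=\prod_A\Mb_{0,A\sqcup\{*\}}$, where $A$ runs over the blocks of size at least 2, and $x\in\Delta_\cS$ if and only if every member of $\cS$ lies in a block. On the factor indexed by $A$, the class $\delta_S$ restricts to a boundary class for $S\subsetneq A$, and $\delta_A$ restricts to $-\psi_*$. By a theorem of Yuzvinsky \cite{Yu,FY}, the admissible monomials in these classes form a $\Z$-basis of $H^*(\Mb_{0,A\sqcup\{*\}})$. Thus \eqref{decomp} is an isomorphism on stalks.

Now take the derived tensor product of \eqref{decomp} with $\Q/\Z$ and pass to hypercohomology. Every class on the retract $\Delta_\cS$ extends to $L_E$, so $H^i(Y_E;\Q/\Z)$ is spanned by the classes $\mu\cup\rho^*y$ with $y\in H^*(L_E;\Q/\Z)$. By hypothesis, all of these vanish on $\alpha$. Hence every character of $H_i(Y_E)$ vanishes on $\alpha$.
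\end{proof}

\begin{proposition}\label{local}
The module $H_i(Y_\bullet)$ has level $\leq i$.
\end{proposition}

\begin{proof}
If $S_\bullet$ is not nested, then two of the divisors $D_{S_j}$ are disjoint, and $\Phi_{S_\bullet}=0$. If it is nested, then $\delta_{S_1}\cdots\delta_{S_k}\cap\alpha$ is pushed forward from $D_{S_\bullet}$, so $\Phi_{S_\bullet}$ lands in the subgroup $H_{i-2k}(\Delta_{S_\bullet})$ of $H_{i-2k}(L_E)$. Put
$$R_k(E):=\bigoplus_{(S_1,\ldots,S_k)\text{ nested}}H_{i-2k}(\Delta_{S_\bullet}).$$
This is an $\FSop$-module, in which $f$ sends the summand $S_\bullet$ to the summand $f^{-1}(S_\bullet)$ by $(\Delta_f)_*$. By \eqref{pull}, the projection formula, and Lemma \ref{inj}, the maps $\Phi_{S_\bullet}$ embed $H_i(Y_\bullet)$ as a submodule of $\bigoplus_{k\leq i/2}R_k$. It remains to show that each $R_k$ has level $\leq i$.

Call $\{j\mid e\in S_j\}$ the pattern of $e$, and let $\cA$ be the set of nonempty patterns that occur. A nonempty pattern is determined by the smallest $S_j$ containing $e$, so $|\cA|\leq k$. Taking preimages under a surjection does not change $\cA$, so $R_k$ splits into finitely many summands indexed by the possible sets $\cA$.

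Fix one such set. Nestedness implies that having nonempty intersection is an equivalence relation on $\cA$; let $T$ be the set of classes. A tuple of type $\cA$ is the same as a decomposition of $E$ into a set $E_0$ of elements with empty pattern and nonempty sets indexed by $\cA$. For such a tuple, $\Delta_{S_\bullet}\cong L_{T\sqcup E_0}$. The summand indexed by $\cA$ is therefore the convolution of the shift $H_{i-2k}(L_\bullet)_T$ with $|\cA|$ copies of $P_1$. Since $P_1$ has level $\leq0$, Proposition \ref{light} and Lemma \ref{conv} show that this has level at most $(i-2k)+2|\cA|\leq i$.
\end{proof}

\section{The main theorem}\label{sec:main}
To globalize Proposition \ref{local}, we work one fiber of the forgetful map at a time, as Tosteson does in \cite{To2}.

\begin{lemma}\label{global}
Let $C$ be a family of prestable marked curves over a separated Deligne-Mumford stack $B$ of finite type. If $H_q(C_b[\bullet])$ has level $\leq q$ for every $q$ and every fiber $C_b$, then $H_i(C[\bullet])$ has level $\leq i$ for every $i$.
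\end{lemma}

\begin{proof}
Suppose first that $B$ is an affine variety. Choose a finite triangulation of its projective closure in which each locus in $B$ with a fixed number of nodes is a union of open simplices, and pass to the barycentric subdivision. The open stars of the vertices lying in $B$ cover $B$, and each nonempty intersection is the open star of a simplex $\sigma$. By Lemma \ref{constr}(2), for every $E$, the hypercohomology of $R\pi_*(\Q/\Z)$ on this star equals its stalk at the barycenter of $\sigma$. Thus Lemma \ref{cover} applies.

In general, choose an affine \'etale atlas of $B$. The terms $B_p$ of its nerve are affine and of finite type. The result follows from the first case and the spectral sequence of $\FSop$-modules $E^1_{p,q}=H_q(C[\bullet]\times_BB_p)\Rightarrow H_{p+q}(C[\bullet])$.
\end{proof}

\begin{theorem}\label{main}
For all $g$ and $i$, the $\FSop$-module $H_i(\Mb_{g,\bullet};\Z)$ has level $\leq i$. In particular, it is finitely generated.
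\end{theorem}

\begin{proof}
Let $C$ be the universal curve over $\Mb_{g,3}$. Lemma \ref{constr}(1) and Proposition \ref{local} verify the hypothesis of Lemma \ref{global}, so $H_i(\Mb_{g,[3]\sqcup\bullet})$ has level $\leq i$. When $E$ is nonempty and $2g-2+|E|>0$, the forgetful map $\Mb_{g,[3]\sqcup E}\to\Mb_{g,E}$ has a section and commutes with the maps $\gamma_f$. Away from the empty set, $H_i(\Mb_{g,\bullet})$ is therefore a subquotient of $H_i(\Mb_{g,[3]\sqcup\bullet})$. Its value on the empty set is a finitely generated group, which splits off as a summand of level $\leq0$.
\end{proof}

Combining this with Theorem \ref{level} and the universal coefficient theorem gives the following.

\begin{corollary}\label{cor}
Fix $g$ and $i$.
\begin{enumerate}
\item There is a positive integer that kills the torsion of $H_i(\Mb_{g,n};\Z)$ for every $n$.
\item For any field $\F$, the series $\sum_n\dim H_i(\Mb_{g,n};\F)\,u^n$ is a rational function with poles in $\{1/j\mid1\leq j\leq\lfloor i/2\rfloor+1\}$.
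\item Every Specht module in $H_i(\Mb_{g,n};\Q)$ has at most $i+1$ rows.
\end{enumerate}
\end{corollary}

We next compute the dominant pole. Since this is a question about dimensions alone, we can use the stratification of $\Mb_{g,n}$ itself. In odd degree we need two known results. Bergstr\"om, Faber, and Payne \cite{BFP}, extending \cite{AC}, proved that $b_i(\Mb_{g,n})=0$ for all odd $i\leq9$. Canning, Larson, and Payne \cite{CLP1} proved that $b_{11}(\Mb_{g,n})=0$ unless $g=1$, in which case it equals $2\binom{n-1}{10}$ by work of Getzler.

\begin{theorem}\label{asymp}
Fix $g\geq0$ and $k\geq1$, and let $n\to\infty$.
\begin{enumerate}
\item For any field $\F$, we have
$$\dim H^{2k}(\Mb_{g,n};\F)\sim\binom{g+k}{k}\frac{(k+1)^{n+k-1}}{(k+1)!}.$$
The classes of boundary strata span a subspace of codimension $O(n^ck^n)$ for some constant $c$.
\item If $g\geq1$, we have
$$b_{2k+11}(\Mb_{g,n})\sim2\binom{g+k-2}{k-1}\frac{n^{10}\,(k+1)^{n+k-11}}{10!\;k!}.$$
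\end{enumerate}
\end{theorem}

\begin{proof}
For a stable graph $\Gamma$, let $\M_\Gamma=[\prod_v\M_{g_v,n_v}/\Aut\Gamma]$ be the corresponding stratum. As in Section \ref{sec:ss}, there is a spectral sequence
\begin{equation}\label{strata}
E_1^{p,q}=\bigoplus_{\Gamma\text{ with $p$ edges}}H^{q-p}(\M_\Gamma;\F)\;\Longrightarrow\;H^{p+q}(\Mb_{g,n};\F).
\end{equation}
For $m\geq1$, the fiber of $\M_{h,m+1}\to\M_{h,m}$ is homotopy equivalent to a wedge of $2h+m-1$ circles. Thus, for fixed $h$ and $j$, the stack $\M_{h,m}$ has a CW model with $O(m^{2j})$ cells of dimension $j$. Since $|\Aut\Gamma|\leq(2p)!$, it follows that $\dim H^j(\M_\Gamma;\F)=O(n^{2j})$ when $g$, $p$, and $j$ are fixed.

Call a quantity negligible if it is $O(n^ck^n)$ for some $c$. Call $\Gamma$ {\bf typical} if it is a tree with $k+1$ vertices, each carrying at least three legs. A graph with at most $k$ edges that is not typical either has at most $k$ vertices or has a vertex with at most two legs. There are $O(n^2k^n)$ such graphs, so their contribution to any fixed term of \eqref{strata} is negligible.

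Typical graphs have no automorphisms. Each arises in exactly $(k+1)!$ ways from one of the $(k+1)^{k-1}$ trees on $[k+1]$, a distribution of the genus among the vertices, and a map $[n]\to[k+1]$ with all fibers of size at least three.

In total degree $2k$, only terms with $p\leq k$ are nonzero, and those with $p<k$ are negligible. The term $E_1^{k,k}$ has a basis indexed by the graphs with $k$ edges. All differentials leaving it vanish, and those entering it come from negligible terms. Up to a negligible error, both $H^{2k}(\Mb_{g,n};\F)$ and its subspace $E_\infty^{k,k}$, which is the span of the strata classes, therefore have dimension equal to the number of typical graphs. There are $\binom{g+k}{k}$ distributions of the genus, so statement 1 follows.

For statement 2, let $i=2k+11$ and $\F=\Q$. After twisting the $p^\text{th}$ column by $\Q(-p)$, the spectral sequence \eqref{strata} is one of mixed Hodge structures, and its abutment is pure. Taking the Euler characteristic in weight $i$ gives
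\begin{equation}\label{euler}
b_i(\Mb_{g,n})=\sum_{p}\;\sum_{\Gamma\text{ with $p$ edges}}\;\sum_{j\leq i-2p}(-1)^{j+1}\dim\gr^W_{i-2p}H^j(\M_\Gamma;\Q).
\end{equation}
Deligne's weight spectral sequence \cite{De} computes $\gr^W_wH^*(\M_{h,m};\Q)$ from the degree $w-2e$ cohomology of the products of compactified moduli spaces indexed by graphs with $e$ edges. By the vanishing of odd cohomology in degrees at most $9$ and the K\"unneth formula, this is zero for odd $w\leq9$. For $w=11$, it equals $H^{11}(\Mb_{h,m};\Q)$, placed in degree $11$.

It follows that graphs with $p>k$ contribute nothing to \eqref{euler}, and that a typical graph contributes $\sum_{g_v=1}2\binom{n_v-1}{10}$. For a fixed tree on $[k+1]$, there are $k+1$ choices of the genus one vertex $v$ and $\binom{g+k-2}{k-1}$ distributions of the remaining genus. The sum of $\binom{n_v-1}{10}$ over the placements of the legs is asymptotic to $n^{10}(k+1)^{n-10}/10!$. Multiplying these numbers by $2(k+1)^{k-1}/(k+1)!$ gives the result.
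\end{proof}

\section{Generators and relations}\label{sec:gen}
In this section all coefficients are rational. The Noetherian argument above gives no bound on the degrees of generators, so we use the boundary induction of Arbarello and Cornalba \cite{AC}. The idea of pushing classes into the boundary until only boundedly many vertices carry homology also underlies \cite{To1,CLP2,Chen}. The new points are the sharp count and the treatment of relations.

\begin{theorem}\label{pres}
For all $g\geq0$ and $i>0$, the module $H_i(\Mb_{g,\bullet};\Q)$ is the quotient of a projective module generated in degrees $\leq3i/2+1$ by a submodule generated in degrees $\leq3i/2+2$.
\end{theorem}

\begin{proof}
The groups $\cH_j(g,m):=H_j(\Mb_{g,m};\Q)$ form a graded modular operad $\cH$ under gluing \cite{GK}. Put $\Mb_\Gamma:=\prod_v\Mb_{g_v,n_v}$. By \cite{De}, the complex
\begin{equation}\label{wt}
\cdots\to\bigoplus_{\text{2 edges}}\big(H_j(\Mb_\Gamma;\Q)\otimes\det\big)_{\Aut\Gamma}\to\bigoplus_{\text{1 edge}}H_j(\Mb_\Gamma;\Q)_{\Aut\Gamma}\to\cH_j(g,m)\to0,
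\end{equation}
where $\det$ is the sign character of the action on edges, has homology in position $p$ dual to $\gr^W_jH_c^{j+p}(\M_{g,m};\Q)$. For $g>0$, this group vanishes when $j+p<2g-2+m$, by Harer's computation of the virtual cohomological dimension \cite{Har}. For $g=0$, the group $H_c^a(\M_{0,m};\Q)$ is pure of weight $2(a-m+3)$, so the homology vanishes unless $m=j/2+3+p$.

For $j>0$, call the triple $(g,m,j)$ {\bf {\boldmath$p$}-exceptional} if
$$g=0\text{ and }m\leq j/2+3+p,\qquad\text{or}\qquad g>0\text{ and }m\leq j+2-2g+p.$$
If the triple is not $p$-exceptional, then \eqref{wt} is exact in positions $\leq p$. If it is $p$-exceptional and $j\geq2$, then
\begin{equation}\label{valence}
m-1\leq3j/2+p.
\end{equation}

Let $\cG\subset\cH$ be the sum of the $0$-exceptional pieces. It vanishes in degree 1, since $\Mb_{0,3}$ and $\Mb_{1,1}$ have no first homology. Let $\cF$ be the modular operad obtained by freely adjoining $\cG$ to the suboperad $\cH_0$ of point classes. Let $\cK$ be the kernel of $\cF\to\cH$, and note that $\cK_0=\cK_1=0$. Let $\cF'$ be the quotient of $\cF$ by the ideal generated by the $1$-exceptional pieces of $\cK$.

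We claim that $\cF'\to\cH$ is an isomorphism. This is clear in degree zero, and in degree $j>0$ we use induction on $3g-3+m$. Surjectivity holds by construction for $0$-exceptional triples, and by exactness of \eqref{wt} for the others. Injectivity holds by construction for $1$-exceptional triples. For any other triple we have $\cG_j(g,m)=0$, so $\cF'_j(g,m)$ is spanned by compositions along one edge. By induction and the associativity of composition, it is a quotient of the cokernel of the map from position 2 to position 1 in \eqref{wt}. That cokernel is $\cH_j(g,m)$, which proves the claim.

We now describe $\cF_i$ for $i>0$. Since each $\cH_0(h,m)$ is spanned by the class of a point, all edges between vertices decorated by $\cH_0$ may be contracted. Hence $\cF_i(g,E)$ is a direct sum over connected bipartite graphs of total genus $g$, with coinvariants taken under automorphisms. Black vertices are decorated by elements of $\cG$ whose degrees $j_v\geq2$ add up to $i$. White vertices carry a genus, and all legs are attached to them. Each white vertex is either stable or bivalent of genus zero, the latter standing for the identity.

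A surjection acts by replacing each leg with its preimages, attached to the same white vertex. Therefore $\cF_i(g,\bullet)$ is a direct sum of coinvariants, under finite groups, of sums of modules $P_d\otimes\Q$, where $d$ counts the white vertices that carry legs. In particular, it is projective. If the black vertices have valences $m_v$, then the graph has $\sum m_v$ edges. Since it is connected, \eqref{valence} gives
$$d\leq\#\{\text{white vertices}\}\leq1+\sum_v(m_v-1)\leq1+3i/2.$$

By the claim, $\cK_i(g,\bullet)$ is spanned by the images of graphs of the same kind, except that one black vertex is decorated by a $1$-exceptional element of $\cK$. Using \eqref{valence} with $p=1$ at that vertex, the same count shows that $\cK_i(g,\bullet)$ is generated in degrees $\leq2+3i/2$.
\end{proof}

\begin{remark}
Tosteson \cite{To1} proved that, for some unspecified $N$, the group $H_i(\Mb_{g,E};\Q)$ is always the colimit of the groups $H_i(\Mb_{g,F};\Q)$ over surjections $E\to F$ with $|F|\leq N$. Theorem \ref{pres} shows that $N=\lfloor3i/2\rfloor+2$ works in every genus when $i>0$. We do not obtain explicit degrees of generation over $\Z$.
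\end{remark}

\begin{proposition}\label{sharp}
For $k\geq1$, the module $H_{2k}(\Mb_{0,\bullet};\Q)$ is not generated in degrees $\leq3k$.
\end{proposition}

\begin{proof}
Let $n=3k+1$. We need a nonzero class in $H^{2k}(\Mb_{0,n};\Q)$ that vanishes on every divisor $D_{\{a,b\}}$. We use Witten's $3$-spin class.

Equip $\Q e_0\oplus\Q e_1$ with the symmetric form for which $(e_0,e_1)=1$ and both basis vectors are isotropic. The potential $x_0^2x_1/2+x_1^4/24$ satisfies the WDVV equations, because a two-dimensional unital algebra is associative. By \cite{KM}, there are multilinear classes $I_m\in H^*(\Mb_{0,m};\Q)$ that satisfy the splitting axiom and whose integrals are the $m^\text{th}$ derivatives of the potential at the origin. Since $I_3(e_1,e_1,-)=0$, the class $I_n(e_1,\ldots,e_1)$ vanishes on every $D_{\{a,b\}}$.

For $k=1$, this class has integral 1. For $k\geq2$, take a trivalent tree with $k+1$ ends, and attach to $k$ of its ends a four-valent vertex with three legs. This defines a closed stratum of dimension $k$. In the splitting formula, each four-valent vertex contributes a factor of 1 and passes the unit $e_0$ to the trivalent tree. The integral over the stratum is therefore $(e_0,e_1)=1$. Thus the degree $2k$ part of $I_n(e_1,\ldots,e_1)$ is nonzero.
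\end{proof}

\section{Examples}
We compare our results with three cases that can be computed directly.

\begin{example}
For $g\geq3$ and $n\geq1$, the description of $H^2$ in \cite{AC} gives
$$b_2(\Mb_{g,n})=(g+1)2^{n-1}+1.$$
Both poles allowed by Corollary \ref{cor} occur, and the leading term is that of Theorem \ref{asymp}(1). The genus affects the coefficient of $2^n$ but not the base.
\end{example}

\begin{example}
For $g\geq2$, the computation of $H^{13}$ in \cite{CLPW} gives $b_{13}(\Mb_{g,n})=2^{n-9}\binom{n}{10}$. This agrees with the case $k=1$ of Theorem \ref{asymp}(2).
\end{example}

\begin{example}
The stack $\Mb_{1,1}$ is the weighted projective line with weights 4 and 6, so $H_3(\Mb_{1,1};\Z)\cong\Z/24$. This group is a summand of $H_3(\Mb_{1,n};\Z)$ for every $n\geq1$. Thus torsion can persist for all $n$, although by Corollary \ref{cor}(1) its exponent stays bounded.
\end{example}

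\section{The relative case}
Lemma \ref{global} places no condition on the singularities of the base, so the argument extends to arbitrary families.

\begin{theorem}\label{rel}
Let $C$ be a family of prestable marked curves over a nonempty separated Deligne-Mumford stack of finite type.
\begin{enumerate}
\item The module $H_i(C[\bullet];\Z)$ has level $\leq i$.
\item For every $k\geq1$, the ratio $b_{2k}(C[n])/(k+1)^n$ tends to a positive limit.
\item For any projective variety $X$, curve class $\beta$, and genus $g$, the module $H_i(\Mb_{g,\bullet}(X,\beta);\Z)$ has level $\leq i$. In particular, it is finitely generated, and all three statements of Corollary \ref{cor} hold for $\Mb_{g,n}(X,\beta)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a fiber $C_b$, and add at least one marking so that it becomes stable. Let $W$ and $Y_E$ be as in Section \ref{sec:curves} for this stable curve, and let $\widetilde C\to W$ be the Kuranishi family with the added markings forgotten. The forgetful map $Y_E\to\widetilde C[E]$ commutes with the maps $\gamma_f$. It is a proper map of degree one between complex manifolds, so it is surjective on integral homology by Poincar\'e duality. By Lemma \ref{constr}(1), the module $H_q(C_b[\bullet])$ is thus a quotient of $H_q(Y_\bullet)$. Statement 1 now follows from Proposition \ref{local} and Lemma \ref{global}.

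The limit in statement 2 exists by Theorem \ref{level}(2). Attaching a rational tail at a fixed smooth unmarked point of one fiber defines a map $\Mb_{0,n+1}\to C[n]$. The classes $\delta_S$ are defined on $C[n]$ by pullback from the universal case, and they restrict to the boundary classes, which generate the ring $H^*(\Mb_{0,n+1})$ \cite{Keel}. Hence $b_{2k}(C[n])\geq b_{2k}(\Mb_{0,n+1})$, and the limit is positive by Theorem \ref{asymp}(1).

If $\beta\neq0$, statement 3 is statement 1 for the universal curve over $\Mb_{g,0}(X,\beta)$. If $\beta=0$, we apply statement 1 over $\Mb_{g,3}\times X$ and forget the three markings, as in the proof of Theorem \ref{main}.
\end{proof}

\end{document}
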